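\documentclass[reqno,12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{co}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\calM}{\mathcal{M}}

\begin{document}

\title{Integer points on algebraic curves, affine length, and uniformity in Siegel's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that an irreducible algebraic curve of degree $d$ in $\R^n$, contained in no hyperplane, has at most $c(n,d)(1+\ell)$ integer points, where $\ell$ is its affine length. The same inequality holds for every arc, bounded or not, except on an explicit family of monomial curves; in the plane the only exceptions are the hyperbolas. Neither the height of the curve nor the rank of its Jacobian appears.

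It follows that Siegel's theorem is locally uniform for the real topology: the number of integer zeros of an irreducible polynomial $f(x,y)$ of degree $d$ stays bounded near any polynomial whose leading form has no real linear factor of multiplicity $\ge d/2$. In particular, one bound is valid for all members of a general pencil of plane curves of degree $d\ge5$. We also extend the Bombieri--Pila estimate, with exponent $O(1/d)$, from boxes to hyperbolic regions of infinite area. For instance, an irreducible plane curve of degree $d\ge3$ passes through at most $c(d)$ convergents $(q,p)$ of any given real number.
\end{abstract}

\section{Introduction}

Our subject is the number of integer points on an algebraic curve, and the extent to which it can be bounded independently of the coefficients. We first review what is known. Siegel~\cite{siegel} proved that this number is finite if the curve has positive genus or at least three points at infinity, and he raised the question of a bound not involving the size of the coefficients. Some restriction is needed, because $x^3+y^3=h$ has arbitrarily many solutions for suitable $h$; see~\cite{mahler}. The model for a positive answer is the following result of Evertse~\cite{evertse}, sharpened by Bombieri and Schmidt~\cite{bs}.

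\medskip

{\em If $F\in\Z[x,y]$ is an irreducible form of degree $d\ge3$, the number of integer solutions of $F(x,y)=1$ is bounded in terms of $d$ only.}

\medskip

The proofs rest on the factorization of $F$ into linear forms, and much less is known for general families. Caporaso, Harris and Mazur~\cite{chm} obtained uniform bounds for rational points in genus $\ge2$, and Abramovich~\cite{abr} for stably integral points in genus $1$, but they assume conjectures of Lang and Vojta. The unconditional bound of Dimitrov, Gao and Habegger~\cite{dgh} is exponential in the rank of the Jacobian. For curves with at least three points at infinity, Corvaja and Zannier~\cite{cz1,cz2} replaced the Jacobian with the Subspace Theorem. Their method counts uniformly the points which are large with respect to the height of the curve, while their bound for the total number depends on this height.

Inside a box, on the other hand, there is a completely uniform estimate.

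\begin{theo}[Bombieri--Pila~\cite{bp}]\label{th:bp}
An irreducible plane curve of degree $d$ has at most $c(d,\eps)X^{1/d+\eps}$ integer points in a square of side $X\ge1$.
\end{theo}

Our main result replaces the size of the box with a quantity attached to the real curve itself, which is often finite even though the curve is unbounded.

\begin{defi}
By a {\em curve} we mean an irreducible closed algebraic curve $C\subset\C^n$, $n\ge2$, defined over $\R$ and contained in no affine hyperplane. An {\em arc} of $C$ is a connected set of smooth real points of $C$, bounded or not. The {\em affine length} is the measure $\ell$ on $C(\R)$ given, in any local parametrization $\gamma$, by
$$
d\ell=\big|\det\big(\gamma'(t),\ldots,\gamma^{(n)}(t)\big)\big|^{1/\nu}\,dt,\qquad \nu=\frac{n(n+1)}2 .
$$
We say that $C$ is {\em exceptional} if $n=2k$ and $C$ is the image, under an invertible real affine map, of $\{(t^{a_1},t^{-a_1},\ldots,t^{a_k},t^{-a_k}):t\in\C^*\}$ for some integers $0<a_1<\cdots<a_k$.
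\end{defi}

Thus the exceptional plane curves are the hyperbolas, and no curve is exceptional when $n$ is odd.

\begin{theo}\label{th:main}
There is a constant $c(n,d)$ such that every curve $C\subset\C^n$ of degree $d$ satisfies
\begin{equation}\label{eq:total}
\#(C\cap\Z^n)\le c(n,d)\,\big(1+\ell(C(\R))\big).
\end{equation}
If $C$ is not exceptional, then for every arc $\Gamma$ of $C$ we have
\begin{equation}\label{eq:arc}
\#(\Gamma\cap\Z^n)\le c(n,d)\,\big(1+\ell(\Gamma)\big).
\end{equation}
\end{theo}

The curve $(t,t^2,\ldots,t^n)$ shows that the dependence on $\ell(\Gamma)$ is optimal, and we shall see in Section~\ref{sec:remarks} that the exceptional curves must be left out of~\eqref{eq:arc}. Affine length and Wronskians are familiar in lattice point problems on the dilates of a fixed compact arc; see for instance~\cite{petrov,huxley}. Here the curve is arbitrary and the arc may go to infinity. For example, the curve $F(x,y)=1$ above has finite affine length, so that~\eqref{eq:total} contains Thue's theorem.

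\medskip

Since $\ell$ depends only on the real shape of the curve, we obtain an answer to Siegel's question which is local for the real topology.

\begin{theo}\label{th:local}
Let $f_0\in\R[x,y]$ have degree $d\ge3$, and assume that its homogeneous part of degree $d$ has no real linear factor of multiplicity $\ge d/2$. Then there are a neighbourhood $U$ of $f_0$ in the space of real polynomials of degree $d$, and a number $B$, such that every $f\in U$ irreducible over $\C$ has at most $B$ zeros in $\Z^2$.
\end{theo}

The set $U$ contains rational polynomials of arbitrarily large height. Some assumption on the multiplicities is necessary. Indeed $k^{-3}\big((x+ky)^3+y^3-h\big)$ has as many integer zeros as $x^3+y^3-h$, and it tends to $y^3$ as the integer $k$ tends to infinity.

By compactness, Theorem~\ref{th:local} gives a single bound in any real linear system all of whose members satisfy its assumption. For instance, given $p,q\in\Z[x,y]$ of degree $\le2$, the number of integer points on the irreducible cubics
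$$
a\,\big(x^3-3xy^2+p(x,y)\big)+b\,\big(3x^2y-y^3+q(x,y)\big)=0
$$
is bounded independently of $a$ and $b$. In higher degree, this is the general behaviour.

\begin{co}\label{cor:systems}
Let $k\ge1$ and $d\ge2k+3$. Let $F_0,\ldots,F_k\in\R[x,y]$ be polynomials of degree $d$ whose coefficients lie outside a certain proper algebraic subset. Then the number of solutions $(x,y)\in\Z^2$ of
$$
\lambda_0F_0(x,y)+\cdots+\lambda_kF_k(x,y)=0
$$
is bounded independently of $(\lambda_0,\ldots,\lambda_k)\in\R^{k+1}\setminus\{0\}$.
\end{co}

With $k=1$, this says that a general rational function of degree $d\ge5$ in two variables takes each value a bounded number of times on $\Z^2$. As far as we know, Corollary~\ref{cor:systems} was previously available only under Lang's conjecture, through~\cite{chm}.

\medskip

Our second application is a version of Theorem~\ref{th:bp} for regions of infinite area.

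\begin{theo}\label{th:hyp}
Let $C$ be a plane curve of degree $d\ge3$. Let $L_1,L_2\in\C[x,y]$ have degree $1$, with linear parts whose determinant has modulus $1$. For any $M\ge1$, the number of points $P\in C\cap\Z^2$ such that $|L_1(P)L_2(P)|\le M$ is at most $c(d)\,M^{4/(3d)}$.
\end{theo}

The exponent cannot be less than $1/(d+1)$, because of the curve $y=x^d$. The coefficients of $L_1$ and $L_2$ may be transcendental. Taking $L_1=x$, $L_2=\alpha x-y$ and $M=1$, we get the following statement, which is false for conics.

\begin{co}
Let $\alpha$ be any real number and $C$ any plane curve of degree $d\ge3$. At most $c(d)$ convergents $p/q$ of $\alpha$ satisfy $(q,p)\in C$.
\end{co}

Theorem~\ref{th:hyp} also contains Evertse's theorem, though not his explicit bound. Write $F=L_1\cdots L_d$. At a solution of $F=1$ we have $\prod_{i<j}|L_iL_j|=1\le\prod_{i<j}|\det(L_i,L_j)|$, since the discriminant of $F$ is a non-zero integer. Hence $|L_iL_j|\le|\det(L_i,L_j)|$ for some $i<j$.

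\medskip

Let us indicate why the height disappears. The usual gap principles count the small solutions of a Diophantine inequality of height $H$ with a loss of $\log\log H$, and for inequalities this loss is unavoidable~\cite{ms}; compare also~\cite{wilkie}. An algebraic curve, however, is determined by any $d^2+1$ of its points. We choose $d^2+1$ integer points which span simplices as small as possible, of volume at most $H$ say, and we use them as a system of coordinates. In these coordinates, the Subspace Theorem shows that all integer points but a bounded number have size $H^{O(1)}$. Now an arc of affine length $\le1$ and size $H^{O(1)}$ can be cut into a bounded number of pieces spanning simplices of volume $O(H^{1/2})$. Unless $H$ is bounded, the minimality of $H$ prevents any piece from containing $d^2+1$ integer points.

Several ingredients come from earlier work. Applying the Subspace Theorem to functions adapted to a place at infinity is the idea of Corvaja and Zannier~\cite{cz1}. Heath-Brown~\cite{hb} bounds the height of a curve by means of its points, and Bombieri and Schmidt~\cite{bs} normalize a Thue equation by means of one of its solutions.

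\medskip

Section~\ref{sec:real} contains the real geometry we need. Theorem~\ref{th:main} is proved in Section~\ref{sec:main}, and its consequences in Section~\ref{sec:appl}. In Section~\ref{sec:remarks} we discuss the exceptional curves and what remains open.

\section{Affine length and volumes of simplices}\label{sec:real}

In this section we compare the affine length of a piece of curve with the volumes of the simplices it spans. No arithmetic is involved.

\subsection{Setting and bounds for derivatives}\label{ssec:setting}

Let $C\subset\C^n$ be a curve of degree $d$. The letter $c$ denotes positive constants depending only on $n$ and $d$, not always the same, and $|\cdot|$ is the Euclidean norm. For $X\subset\R^n$ we put
$$
\Delta(X)=\sup_{Q_0,\ldots,Q_n\in X}\big|\det(Q_1-Q_0,\ldots,Q_n-Q_0)\big| .
$$
An affine map of determinant $D$ multiplies both $\Delta$ and $\ell^{\nu}$ by $|D|$.

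The curve $C$ has at most $c$ singular points, and its smooth real points form at most $c$ arcs. Its genus is at most $d^2$, and each coordinate $x_i$ is a non-constant function of degree $\le d$ on it. If $g$ is a rational function of degree $k$ on $C$, then $dg/dx_1$ has degree $\le c(k+1)$. Consequently, a function obtained from the coordinates and real constants by a bounded number of field operations and derivations $d/dx_1$ is either constant or takes each value at most $c$ times. To {\em cut} an arc at $g=a$, where $g$ is such a function with no pole on the arc, means to remove the points where $g=a$; if $g$ is constant we remove nothing. This leaves at most $c$ arcs, on each of which $g-a$ has constant sign (possibly zero).

Removing the zeros of $dx_1$ and cutting at $x_i=\pm1$, we see that the intersection of an arc with $[-1,1]^n$ consists of at most $c$ points and at most $c$ graphs
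\begin{equation}\label{eq:graph}
\big\{(f_1(t),\ldots,f_n(t)):t\in I\big\},\qquad f_1(t)=t,\quad |f_i|\le1,
\end{equation}
where the $f_i$ are analytic on an open interval $I\subset[-1,1]$. We identify subsets of $I$ with their images on $C$, and we let
$$
W_k=\det\big(f_i^{(j)}\big)_{1\le i,j\le k}\quad(1\le k\le n),\qquad W_0=W_{-1}=1 ,
$$
so that $d\ell=|W_n|^{1/\nu}dt$. The next lemma goes back to~\cite{bp}.

\begin{lem}\label{lem:der}
Let $\lambda\ge1$. Apart from at most $c$ points, $I$ is a union of at most $c$ intervals $J$, each of which has length $\le2/\lambda$ or satisfies $|f_i^{(j)}|\le\lambda^j$ on $J$ for all $1\le i,j\le n$.
\end{lem}

\begin{proof}
Cut at $f_i^{(j)}=\pm\lambda^j$. On a resulting interval $J$, each inequality $|f_i^{(j)}|\le\lambda^j$ holds everywhere or nowhere, and it holds for $j=0$. If one of them fails, take it with $j$ minimal. For $t,t'\in J$, the mean value theorem gives
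$\lambda^j|t-t'|\le|f_i^{(j-1)}(t)-f_i^{(j-1)}(t')|\le2\lambda^{j-1}$.
\end{proof}

\subsection{An upper bound for the length}

Inequalities of the following kind are known in harmonic analysis as Oberlin's condition; see~\cite{oberlin,gressman}. We give the short proof in our case.

\begin{lem}\label{lem:oberlin}
Every Borel set $X\subset C(\R)$ satisfies $\ell(X)\le c\,\Delta(X)^{1/\nu}$.
\end{lem}

\begin{proof}
If $\Delta(X)=0$ then $X$ lies in a hyperplane and is finite, so we may assume $0<\Delta(X)<\infty$. Choose $Q_0,\ldots,Q_n\in X$ with determinant at least $\Delta(X)/2$ in absolute value. Consider the affine map which sends $Q_0$ to $0$ and $Q_i$ to half the $i$-th basis vector. Its determinant is at least $2^{-n}/\Delta(X)$ in absolute value, and it sends $X$ into $[-1,1]^n$ by Cramer's rule. It is therefore enough to show that a graph~\eqref{eq:graph} has affine length $\le c$.

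As $f_1(t)=t$, we have $W_n=\det(f_i^{(j)})_{2\le i,j\le n}$. By Lemma~\ref{lem:der}, $|W_n|\le n!\,\lambda^{\nu-1}$ outside a set of Lebesgue measure $\le c/\lambda$. Taking $\lambda=2^k$ for all $k\ge 0$, we find
$$
\int_I|W_n|^{1/\nu}dt\le c\sum_{k\ge0}2^{k(1-1/\nu)}\,2^{-k}\le c .\qedhere
$$
\end{proof}

\subsection{Cutting a short arc}

The reverse inequality is false, since an arc very close to a broken line has small affine length. The following substitute is enough for us. What matters is that the number of pieces does not depend on $V$.

\begin{prop}\label{prop:cut}
Let $0<\eps<1$ and $V\ge2$, and let $\Gamma$ be an arc with $\ell(\Gamma)^\nu\le1/V$. Then $\Gamma\cap[-1,1]^n$ is a union of at most $c/\eps$ sets $X$ such that $\Delta(X)\le c\,V^{\eps-1}$.
\end{prop}

\begin{proof}
It suffices to treat a graph~\eqref{eq:graph} contained in $\Gamma$. We apply Lemma~\ref{lem:der} with $\lambda=V$. An interval of length $\le2/V$ has $\Delta\le c/V$. On the other intervals we have $|W_k|\le V^a$ for all $k$, with $a=\nu+n!$. Define $b_0=0$ and $b_k=2n(a+b_{k-1})+1$, and cut these intervals at $W_k=\pm V^{-b_k}$ for $1\le k\le n$.

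We use the classical expression of the $f_k$ as iterated integrals~\cite{polya}, as is done for similar purposes in~\cite{dw}. Put $w_j=W_jW_{j-2}/W_{j-1}^2$. Let $J$ be an interval on which $W_1,\ldots,W_{k-1}$ do not vanish, and define operators by $D_1f=f'$ and $D_{j+1}f=(D_jf/w_j)'$. Jacobi's identity for Wronskians gives, by induction,
$$
D_jf=\frac{W_{j-2}}{W_{j-1}^2}\,\mathrm{Wr}(f_1',\ldots,f_{j-1}',f')\qquad(1\le j\le k).
$$
Hence $D_kf_k=w_k$, and the kernel of $D_k$ is spanned by $1,f_1,\ldots,f_{k-1}$. Fixing $t_0\in J$, we deduce that $f_k$ differs by a linear combination of $1,f_1,\ldots,f_{k-1}$ from
$$
g_k(t)=\int_{t_0}^tw_1(t_1)\int_{t_0}^{t_1}w_2(t_2)\cdots\int_{t_0}^{t_{k-1}}w_k(t_k)\,dt_k\cdots dt_1 .
$$
We may thus replace $f_k$ with $g_k$ when computing $\Delta(J)$. If $|J|\le2$ is the length of $J$, then
\begin{equation}\label{eq:gk}
\sup_J|g_k|\le\prod_{j=1}^k\Big(|J|\,\sup_J|w_j|\Big).
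\end{equation}

Now let $J$ be one of the intervals obtained above. Assume first that $|W_k|\le V^{-b_k}$ on $J$ for some $k\ge1$, and take $k$ minimal. Then $|w_j|\le V^{2a+2b_{k-1}}$ for $j<k$, and $|w_k|\le V^{a+2b_{k-1}-b_k}$. By~\eqref{eq:gk} and the choice of $b_k$ we get $|g_k|\le2^n/V$. The other coordinates are bounded by $1$, so $\Delta(J)\le c/V$.

In the remaining case, $V^{-b_n}\le|W_k|\le V^a$ on $J$ for all $k$, so that $V^{-c}\le|w_j|\le V^c$. We cut $J$ at $w_j=\pm V^{m\eps/\nu}$ for all $j$ and all integers $m$ with $|m|\le c\nu/\eps$. This leaves at most $c/\eps$ intervals $J'$, and on each of them $\sup|w_j|\le V^{\eps/\nu}\inf|w_j|$. We apply~\eqref{eq:gk} on $J'$ for $k=1,\ldots,n$. Since $W_n=\prod_jw_j^{\,n+1-j}$, we obtain
$$
\Delta(J')\le c\,V^\eps\,|J'|^\nu\prod_{j=1}^n\inf_{J'}|w_j|^{n+1-j}\le c\,V^\eps\,\ell(J')^\nu\le c\,V^{\eps-1}.\qedhere
$$
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

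After recalling two tools, we count in Section~\ref{ssec:far} the integer points which are far from $d^2+1$ given ones. We combine this with Proposition~\ref{prop:cut} in Section~\ref{ssec:end}.

\subsection{Two tools}

The first one is Schmidt's quantitative Subspace Theorem. We write $H(L)$ for the absolute multiplicative height of the coefficient vector of a linear form $L$.

\begin{theo}[Schmidt~\cite{schmidt}]\label{th:schmidt}
Let $L_1,\ldots,L_m$ be linearly independent linear forms in $m$ variables, with coefficients in a number field of degree $D$ contained in $\C$, and let $0<\delta<1$. The solutions $\mathbf x\in\Z^m$ of
$$
|L_1(\mathbf x)\cdots L_m(\mathbf x)|<|\det(L_1,\ldots,L_m)|\;|\mathbf x|^{-\delta}
$$
such that $|\mathbf x|>\max\big((m!)^{8/\delta},H(L_1),\ldots,H(L_m)\big)$ lie in a union of proper subspaces of $\Q^m$, whose number is bounded in terms of $m$, $D$ and $\delta$ only.
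\end{theo}

The second one is a standard consequence of the Tarski--Seidenberg theorem, which spares us all explicit height computations. We refer to~\cite{vdd} for the facts on semialgebraic sets used in this paper.

\begin{lem}\label{lem:qe}
Let $Z\subset\R^a\times\R^b$ be a semialgebraic set defined over $\Q$. There is a constant $\kappa$ with the following property. Let $H\ge2$, and let $\mathbf u\in\Z^a$ have entries bounded by $H$. If the fibre $Z_{\mathbf u}$ is not empty, it contains a point each of whose coordinates is a root of a non-zero integer polynomial of degree $\le\kappa$ with coefficients bounded by $H^\kappa$. If $Z_{\mathbf u}$ is finite, all its points have this property.
\end{lem}

\begin{proof}
The projection of $Z$ onto its image in $\R^a$ has a semialgebraic section defined over $\Q$, so the first assertion follows from the second. For the second we may assume $b=1$, by projecting on each coordinate. Then $Z$ is described by sign conditions on finitely many polynomials in $\Z[\mathbf u,x]$. An isolated point of $Z_{\mathbf u}$ must be a root of one of them which does not vanish identically in $x$ at $\mathbf u$.
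\end{proof}

\subsection{Distant integer points}\label{ssec:far}

From now on we let $r=d^2+1$.

\begin{prop}\label{prop:far}
There is a constant $c_1\ge1$, depending only on $n$ and $d$, with the following property. Assume that $C$ is not exceptional, and let $H\ge2$ be an integer. Let $\Gamma$ be an arc with $\ell(\Gamma)\le H$, which contains $r$ distinct integer points $P_1,\ldots,P_r$ of norm $\le H$. Then $\Gamma$ contains at most $c_1$ integer points of norm $>H^{c_1}$.
\end{prop}

\begin{proof}
{\em Step 1: definability.} By B\'ezout's theorem, a polynomial of degree $\le d$ which vanishes at $P_1,\ldots,P_r$ vanishes on $C$. Moreover $C$ is the zero set of the polynomials of degree $\le d$ which vanish on it, as one sees by linear projections to the plane. Hence $C$ is defined over $\Q$, and a point $P\in\R^n$ belongs to $C$ if and only if every real polynomial of degree $\le d$ vanishing at $P_1,\ldots,P_r$ vanishes at $P$.

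This is a first order formula whose only parameters are the coordinates of the $P_i$. All the sets considered below are described by first order formulas built on this one, taken from a finite list depending only on $n$ and $d$. Lemma~\ref{lem:qe} therefore applies to them with $\kappa\le c$.

If $C(\R)$ coincides near $P$ with the graph $\gamma$ of a map of class $\mathcal C^n$ over the $x_1$-axis, we put
$$
\Omega(P)=|P|\,\frac{|\det(\gamma',\ldots,\gamma^{(n)})|^{1/\nu}}{|\gamma'|},
$$
the derivatives being taken at $P$. This function is given by such a formula, and it is defined at all real points of large norm. We have $d\ell=\Omega(P)\,ds/|P|$, where $ds$ is the Euclidean length.

\medskip

{\em Step 2: places at infinity.} Let $\p$ be a place at infinity of $C$. We measure functions at $\p$ by their pole order, a zero having negative order. The space of affine functions has a basis with pairwise distinct orders $0,e_1,\ldots,e_n$. We put
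$$
e(\p)=\max_ie_i\ge1,\qquad\sigma(\p)=e_1+\cdots+e_n .
$$
The sum of the $e(\p)$ over all places at infinity is $d$.

Every real point of large norm is close to a real place $\p$. Let $1/t$ be a real local parameter there. If $k$ functions have pairwise distinct orders, their Wronskian with respect to $t$ has order equal to the sum of these orders minus $k(k-1)/2$. It follows that, as $P\to\p$,
\begin{equation}\label{eq:omega}
|P|\asymp|t|^{e(\p)}\qquad\text{and}\qquad\Omega(P)\asymp|t|^{\sigma(\p)/\nu}.
\end{equation}
The implied constants here, and the meaning of ``close to $\p$'' in this step, may depend on $C$. To each real place with $\sigma(\p)\le0$ we now attach an inequality which holds at all real points close to $\p$. Let $N=d^2$ and $\delta=1/(2d^3)$.

\smallskip

$(a)$ {\em Assume that $\sigma(\p)<0$, or that $\sigma(\p)=0$ and $2e(\p)<d$.} In the first case let $\calM_\p=\{1,x_1,\ldots,x_n\}$. In the second case, enlarge this set to a maximal set $\calM_\p$ of monomials of degree $\le N$ which are linearly independent on $C$. Let $m=\#\calM_\p$, and choose a real basis of the span of $\calM_\p$ with pairwise distinct orders at $\p$.

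We claim that the sum of these orders is negative. This is clear in the first case. In the second, a general linear projection maps $C$ birationally onto a plane curve of degree $d$, so that
$$
m\ge dN-\frac{d(d-3)}2>(d-1)N+1\ge 2e(\p)N+1 .
$$
The orders are distinct integers $\le e(\p)N$, so their sum is at most $m\big(e(\p)N-\frac{m-1}2\big)<0$.

Let $\mathbf m_\p(P)$ be the vector of values at $P$ of the monomials in $\calM_\p$. After scaling, our basis is given by real linear forms $L_{\p,1},\ldots,L_{\p,m}$ in $\mathbf m_\p(P)$, of determinant $1$. Their product is $O(|P|^{-1/d})$ near $\p$, whereas $|\mathbf m_\p(P)|=O(|P|^N)$. Hence close to $\p$ we have
\begin{equation}\label{eq:sub}
\prod_{i=1}^m\big|L_{\p,i}(\mathbf m_\p(P))\big|<|\mathbf m_\p(P)|^{-\delta}.
\end{equation}

$(b)$ {\em Assume that $\sigma(\p)=0$ and $2e(\p)\ge d$.} We first show that $\p$ is defined over $\Q$. Suppose that it has a conjugate $\p'\ne\p$. The affine functions have the same set of orders at $\p$ and at $\p'$. Therefore these are the only places at infinity, and $\p'$ is real as well. Any two flags admit a common adapted basis, so there is a real basis $g_0,\ldots,g_n$ of the affine functions whose orders are pairwise distinct both at $\p$ and at $\p'$.

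The sum of the orders of $g_i$ at $\p$ and $\p'$ is its number of zeros at the other places. These non-negative numbers add up to $\sigma(\p)+\sigma(\p')=0$, so they all vanish. Thus the divisor of each $g_i$ is a multiple of $\p-\p'$. Let $u$ be a Laurent monomial in the $g_i$ whose order at $\p$ is the greatest common divisor of their orders. Then each $g_i$ is a real multiple of a power of $u$. The exponents are distinct, one of them is $0$, and they form a symmetric set because the sets of orders at $\p$ and $\p'$ are equal. This means that $C$ is exceptional, contrary to our assumption.

So $\p$ is rational, and we can argue as Runge does~\cite{runge}. The affine function of least order at $\p$ is unique up to a scalar, hence may be taken to be a polynomial $L_\p$ with coprime integer coefficients. Its order is negative, because $\sigma(\p)=0<e(\p)$. Thus close to $\p$ we have
\begin{equation}\label{eq:runge}
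|L_\p(P)|<1 .
\end{equation}

We also need to bound the coefficients of $L_\p$. At any real place at infinity, write the equation of the osculating hyperplane at a nearby point in a basis of affine functions with distinct orders. The coefficient of each basis element is, up to sign, the Wronskian of the $n$ others, so the dominant coefficient is that of the element of least order. Normalize the equations of osculating hyperplanes so that the maximum modulus of their coefficients is $1$. Their limit points as $|P|\to\infty$ then form a finite set, which is described by a first order formula and contains a multiple of $L_\p$. By Lemma~\ref{lem:qe}, the coefficients of $L_\p$ are bounded by $H^c$.

\medskip

{\em Step 3: a uniform choice.} We keep the sets $\calM_\p$ and the polynomials $L_\p$ fixed. Consider the following condition on real numbers $R\ge H$, $\Lambda\ge H$ and on systems $(L_{\p,i})_i$ of real linear forms of determinant $1$:

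\smallskip

{\em At every $P\in C(\R)$ with $|P|\ge R$, the function $\Omega$ is defined and $\Omega(P)\neq\Lambda$. If moreover $\Omega(P)<\Lambda$, then $P$ satisfies one of the inequalities~\eqref{eq:sub} or~\eqref{eq:runge}.}

\smallskip

\noindent By~\eqref{eq:omega}, $\Omega$ tends to infinity at the real places with $\sigma>0$ and is bounded near the others. Step~2 therefore shows that the condition can be met, by taking first $\Lambda$ and then $R$ large enough. It is a first order condition, whose parameters are $H$, the $P_i$ and the coefficients of the $L_\p$; all of these are integers bounded by $H^c$. By Lemma~\ref{lem:qe}, it can be met with $R\le H^c$ and with forms $L_{\p,i}$ of height $\le H^c$ defined over a number field of degree $\le c$. We fix such a choice.

\medskip

{\em Step 4: counting.} Let $P\in\Gamma\cap\Z^n$ with $|P|\ge3R$. Since $|P_1|\le R$, there is a subarc of $\Gamma$ which joins a point of norm $R$ to $P$, and on which the norm is $\ge R$. The function $\Omega-\Lambda$ has constant sign on this subarc. If it were positive, we would have $\ell(\Gamma)\ge\Lambda\log3>H$. Hence $\Omega(P)<\Lambda$, and $P$ satisfies~\eqref{eq:sub} or~\eqref{eq:runge} for one of at most $d$ places $\p$.

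Inequality~\eqref{eq:runge} forces $L_\p(P)=0$, which leaves at most $d$ points. In the case of~\eqref{eq:sub} we have $|\mathbf m_\p(P)|\ge|P|$, so Theorem~\ref{th:schmidt} applies as soon as $|P|>H^c$. It places $\mathbf m_\p(P)$ in one of at most $c$ proper subspaces. The monomials of $\calM_\p$ are linearly independent on $C$, so by B\'ezout's theorem each subspace accounts for at most $dN$ points.
\end{proof}

\subsection{Choice of coordinates and conclusion}\label{ssec:end}

On an exceptional curve, $d\ell$ is a non-zero multiple of $dt/|t|$, so the total length is infinite and~\eqref{eq:total} is trivial. For the other curves,~\eqref{eq:total} follows from~\eqref{eq:arc} by Section~\ref{ssec:setting}. An arc of finite length $\ell$ is a union of at most $\ell+1$ arcs of length $\le1$. It is thus enough to prove that $\#(\Gamma\cap\Z^n)\le c$ when $C$ is not exceptional and $\ell(\Gamma)\le1$.

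We may assume that $\Gamma$ has at least $r$ integer points. Since $r>d$, no hyperplane contains $r$ points of $C$. Hence $\Delta(S)$ is a positive integer for every subset $S$ of $\Gamma\cap\Z^n$ with $r$ elements. We choose $S$ so that
$$
D=\Delta(S)\quad\text{is as small as possible.}
$$
Let $Q_0,\ldots,Q_n\in S$ be such that the matrix $A$ with columns $Q_1-Q_0,\ldots,Q_n-Q_0$ has determinant $\pm D$. Consider the affine map
$$
\psi(P)=D\,A^{-1}(P-Q_0).
$$
It has integer coefficients and determinant $\pm D^{n-1}$. By Cramer's rule, the points of $\psi(S)$ have coordinates bounded by $D$. Moreover $\ell(\psi(\Gamma))\le D^{(n-1)/\nu}\le D$. We can therefore apply Proposition~\ref{prop:far} to the arc $\psi(\Gamma)$ of $\psi(C)$, with $H=nD$. Putting $T=H^{c_1}$, we find that all points $P\in\Gamma\cap\Z^n$, with at most $c_1$ exceptions, satisfy
\begin{equation}\label{eq:box}
\psi(P)\in[-T,T]^n .
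\end{equation}

The map $T^{-1}\psi$ has determinant $\pm1/V$, where $V=T^n/D^{n-1}$ satisfies $2\le V\le T^n$. We apply Proposition~\ref{prop:cut} to $T^{-1}\psi(\Gamma)$ with $\eps=1/(2nc_1)$, and return to the original coordinates. The points of $\Gamma$ satisfying~\eqref{eq:box} are thereby divided into at most $c$ sets $X$ with
$$
\Delta(X)\le c\,V^\eps\le c\,(nD)^{1/2}.
$$
If each of these sets contains fewer than $r$ integer points, we are done. Otherwise the minimality of $D$ gives $D\le c\,(nD)^{1/2}$. Then $D$ and $T$ are bounded in terms of $n$ and $d$. Since $\psi$ maps $\Z^n$ injectively into $\Z^n$, at most $(2T+1)^n\le c$ integer points satisfy~\eqref{eq:box}. Theorem~\ref{th:main} is proved.

\section{Proofs of Theorems~\ref{th:local} and~\ref{th:hyp}}\label{sec:appl}

Both proofs use the following construction. Let $C$ be a plane curve of degree $d$. Let $\calM$ be a set of $m$ monomials of degree $\le N$, which contains $1,x,y$ and is linearly independent on $C$. The non-constant monomials of $\calM$ define a closed embedding $\iota:\C^2\to\C^n$ with $n=m-1$, which maps $\Z^2$ into $\Z^n$. Then $\iota(C)$ is a curve of degree $\le dN$, and for $X\subset\R^2$ we have
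\begin{equation}\label{eq:veronese}
\Delta(\iota(X))=\sup_{P_1,\ldots,P_m\in X}\big|\det\big(\mu(P_k)\big)_{1\le k\le m,\ \mu\in\calM}\big| .
\end{equation}
We estimate this determinant on dyadic pieces of $C$, and deduce a bound for the affine length from Lemma~\ref{lem:oberlin}.

\subsection{Local uniformity}

To prove Theorem~\ref{th:local}, let $C$ be the curve $f=0$, let $N=d^2$, and take $\calM$ maximal. Then
\begin{equation}\label{eq:m}
m=dN-\frac{d(d-3)}2\ge(d-1)(N+1).
\end{equation}
In this subsection, the implied constants depend only on $f_0$.

Choose real linear coordinates $(u,v)$ in which $f_0$ has a non-zero coefficient of $v^d$. For $f$ close to $f_0$, we may divide by this coefficient and assume that it is $1$. The points $P\in C(\R)$ of large norm then satisfy $|u|\asymp|P|$. With $z=1/u$ and $w=v/u$, we have $z^df=\tilde f(z,w)$ for a polynomial $\tilde f$ which is monic of degree $d$ in $w$. If $U$ is small and $X_0$ is large, then at each $P\in C(\R)$ with $|P|\ge X_0$ the number $w$ is as close as we wish to a real root $\alpha$ of $\tilde f_0(0,w)$. We fix $\alpha$, of multiplicity $e$, and consider only the corresponding points. By assumption $2e\le d-1$.

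Hensel's lemma gives a factorization $\tilde f_0\equiv g_0h_0\bmod z^m$ into real polynomials monic in $w$, with $g_0(0,w)=(w-\alpha)^e$ and $h_0(0,\alpha)\ne0$. The two factors are coprime modulo $z$. By the inverse function theorem, for $f$ close to $f_0$ there is a factorization $\tilde f\equiv gh\bmod z^m$ of the same shape, with $g$ and $h$ close to $g_0$ and $h_0$. At our points $|h(z,w)|\gg1$, and hence $g(z,w)=O(|z|^m)$.

For $\mu\in\calM$, the function $z^N\mu$ is a polynomial in $z$ and $w$. Dividing it by $g$, we obtain
$$
z^N\mu(P)=\sum_{i=0}^{m-1}z^i\sum_{j=0}^{e-1}a_{\mu,i,j}\,w^j+O(|z|^m),
$$
where the $a_{\mu,i,j}$ are $O(1)$ and do not depend on $P$.

Now take $m$ such points, with norms in $[X,2X]$ for some $X\ge X_0$. Each row of the matrix $\big(z(P_k)^N\mu(P_k)\big)$ is a sum of vectors of size $O(X^{-i})$, for $0\le i\le m$. For $i<m$, the $i$-th of these vectors lies in a space of dimension $\le e$ which does not depend on the row. When the determinant is expanded by multilinearity, each index $i<m$ thus occurs at most $e$ times in a non-zero term. So this determinant is $O(X^{-s})$, where
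$$
s=\sum_{k=0}^{m-1}\Big\lfloor\frac ke\Big\rfloor\ge\frac{m(m+1-2e)}{2e}>mN ;
$$
the last inequality holds because $m\ge2e(N+1)$ by~\eqref{eq:m}. As $s$ is an integer, the determinant in~\eqref{eq:veronese} is $O(X^{mN-s})=O(X^{-1})$.

For points of norm $\le X_0$ it is $O(1)$. We apply Lemma~\ref{lem:oberlin}, and sum over the real roots $\alpha$ and over $X=2^kX_0$. This gives
$$
\ell\big(\iota(C)(\R)\big)\ll1+\sum_{k\ge0}2^{-k/\nu}\ll1,
$$
and Theorem~\ref{th:local} follows from~\eqref{eq:total}.

\medskip

Let us deduce Corollary~\ref{cor:systems}. In the space of complex polynomials of degree $\le d$, consider those whose part of degree $d$ is zero or has a linear factor of multiplicity $\ge d/2$. They form a closed cone of codimension $\lceil d/2\rceil-1\ge k+1$. The polynomials whose homogenization of degree $d$ is reducible form a closed cone of codimension $d-1\ge k+1$. A general subspace of dimension $k+1$ meets these two cones only at $0$. Then every $\sum\lambda_iF_i$ with $\sum\lambda_i^2=1$ is irreducible and satisfies the assumption of Theorem~\ref{th:local}, and we conclude by compactness of the real sphere.

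\subsection{Hyperbolic regions}

We turn to Theorem~\ref{th:hyp}; here $c$ depends only on $d$. Split $L_1$ and $L_2$ into real and imaginary parts. One of the four resulting pairs has determinant at least $1/4$ in absolute value. After replacing $M$ with $4M$, we may therefore assume that $u=L_1$ and $v=L_2$ are real.

Choose $N\in\{d-3,d-2,d-1\}$ congruent to $2$ or $3$ modulo $4$, so that $N\ge2$. Let $\calM$ consist of all monomials of degree $\le N$; they are linearly independent on $C$ because $N<d$. The integer $n=N(N+3)/2$ is odd, so $\iota(C)$ is not exceptional.

Put $\phi=uv/M$, which is not constant on $C$. There is a non-zero real polynomial $\Phi$ of degree $\le2d$ such that $\Phi(u,\phi)=0$ on $C$. Apart from at most $c$ points, the part of $C(\R)$ where $|\phi|\le1$ is a union of at most $c$ arcs $\Gamma$ of the following kind: $u$ does not vanish on $\Gamma$, and $\phi$ is an analytic function of $u$, equal to the $j$-th real root of $\Phi(u,\cdot)$ for a fixed $j$. By~\eqref{eq:arc}, it is enough to show that $\ell(\iota(\Gamma))\le c\,M^{4/(3d)}$. Changing signs, we may assume that $u>0$ on $\Gamma$. For $k\in\Z$, let $\Gamma_k$ be the part of $\Gamma$ where $2^k\le u\le2^{k+1}$, and let $\omega_k\le2$ be the oscillation of $\phi$ on $\Gamma_k$ (zero if $\Gamma_k$ is empty).

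An affine substitution of determinant $\pm1$ acts with determinant $\pm1$ on the polynomials of degree $\le N$. In~\eqref{eq:veronese} we may thus use the monomials in $u/\lambda$ and $\lambda v$, where $\lambda=2^k/\sqrt M$. Both functions are bounded by $2\sqrt M$ on $\Gamma_k$. After subtracting a multiple of the column of $1$ from that of $uv$, the latter has entries bounded by $M\omega_k$. The degrees of the monomials add up to $2N(n+1)/3$, so
$$
\Delta(\iota(\Gamma_k))\le c\,\omega_k\,M^{N(n+1)/3}.
$$
Since $\frac{N(n+1)}{3\nu}=\frac4{3(N+3)}\le\frac4{3d}$, Lemma~\ref{lem:oberlin} yields
\begin{equation}\label{eq:sumosc}
\ell(\iota(\Gamma))\le c\,M^{4/(3d)}\sum_{k\in\Z}\omega_k^{1/\nu}.
\end{equation}

It remains to bound the sum. For $0<\tau\le1$, let $\rho(\tau)$ be the supremum of $b/a$ over all non-zero real $\Phi$ of degree $\le2d$, all $j$ and all $0<a<b$ such that the $j$-th real root $\phi(u)$ of $\Phi(u,\cdot)$ is of class $\mathcal C^1$ on $[a,b]$ and satisfies $|\phi|\le1$ and $|u\phi'|\ge\tau$ there. Integrating $\phi'$ gives $\tau\log(b/a)\le2$, so $\rho(\tau)$ is finite. The function $\rho$ is semialgebraic, monotonic, and depends only on $d$. Hence it has polynomial growth: $\rho(\tau)\le(2/\tau)^c$.

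The part of $\Gamma$ where $|u\phi'|\ge\tau$ consists of at most $c$ intervals, and therefore meets at most $c\log(2/\tau)$ of the $\Gamma_k$. On the other $\Gamma_k$ we have $\omega_k\le\tau\log2$. Taking $\tau=2^{-i}$ for all $i\ge0$, we get
$$
\sum_{k\in\Z}\omega_k^{1/\nu}\le c\sum_{i\ge0}(i+1)\,2^{-i/\nu}\le c .
$$
Together with~\eqref{eq:sumosc}, this proves Theorem~\ref{th:hyp}.

\section{Concluding remarks}\label{sec:remarks}

For every choice of $a_1,\ldots,a_k$, inequality~\eqref{eq:arc} fails on exceptional curves. Let $b\ge2$ be an integer and $\eta=b+\sqrt{b^2-1}$. The curve with coordinates
$$
\frac{t^{a_i}+t^{-a_i}}2,\qquad\frac{t^{a_i}-t^{-a_i}}{2\sqrt{b^2-1}}\qquad(1\le i\le k)
$$
has an integer point at each $t=\eta^j$, $j\in\Z$. The affine length between two consecutive ones is $O(b^{-k/\nu}\log b)$. Hence an arc of length $1$ contains arbitrarily many of them when $b$ is large.

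\medskip

We have not proved the uniformity statements of~\cite{chm,abr} in general. When a curve is dilated its affine length grows, so Theorem~\ref{th:main} gives no uniform bound for the family $f(x,y)=h$ as $h\to\infty$. For a curve with a single place at infinity, such as $y^2=x^3+ax+b$, every polynomial image has infinite length, and only~\eqref{eq:arc} gives information. We do not know the exact set of polynomials near which the conclusion of Theorem~\ref{th:local} holds. Finally, as always with the Subspace Theorem, we bound the number of integer points and not their size. It would be interesting to extend Theorem~\ref{th:main} to $S$-integral points over number fields, with a suitable notion of length at each place of $S$.

\def\refname{Bibliography}
\begin{thebibliography}{99}

\bibitem{abr} D. Abramovich, {\em Uniformity of stably integral points on elliptic curves}, Invent. Math. {\bf 127} (1997), 307--317.

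\bibitem{bp} E. Bombieri, J. Pila, {\em The number of integral points on arcs and ovals}, Duke Math. J. {\bf 59} (1989), 337--357.

\bibitem{bs} E. Bombieri, W. M. Schmidt, {\em On Thue's equation}, Invent. Math. {\bf 88} (1987), 69--81.

\bibitem{chm} L. Caporaso, J. Harris, B. Mazur, {\em Uniformity of rational points}, J. Amer. Math. Soc. {\bf 10} (1997), 1--35.

\bibitem{cz1} P. Corvaja, U. Zannier, {\em A subspace theorem approach to integral points on curves}, C. R. Math. Acad. Sci. Paris {\bf 334} (2002), 267--271.

\bibitem{cz2} P. Corvaja, U. Zannier, {\em On the number of integral points on algebraic curves}, J. reine angew. Math. {\bf 565} (2003), 27--42.

\bibitem{dw} S. Dendrinos, J. Wright, {\em Fourier restriction to polynomial curves I: a geometric inequality}, Amer. J. Math. {\bf 132} (2010), 1031--1076.

\bibitem{dgh} V. Dimitrov, Z. Gao, P. Habegger, {\em Uniformity in Mordell--Lang for curves}, Ann. of Math. {\bf 194} (2021), 237--298.

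\bibitem{vdd} L. van den Dries, {\em Tame topology and o-minimal structures}, London Math. Soc. Lecture Note Series {\bf 248}, Cambridge Univ. Press, 1998.

\bibitem{evertse} J.-H. Evertse, {\em On equations in $S$-units and the Thue--Mahler equation}, Invent. Math. {\bf 75} (1984), 561--584.

\bibitem{gressman} P. T. Gressman, {\em On the Oberlin affine curvature condition}, Duke Math. J. {\bf 168} (2019), 2075--2126.

\bibitem{hb} D. R. Heath-Brown, {\em The density of rational points on curves and surfaces}, Ann. of Math. {\bf 155} (2002), 553--595.

\bibitem{huxley} M. N. Huxley, {\em The integer points in a plane curve}, Funct. Approx. Comment. Math. {\bf 37} (2007), 213--231.

\bibitem{mahler} K. Mahler, {\em On the lattice points on curves of genus $1$}, Proc. London Math. Soc. (2) {\bf 39} (1935), 431--466.

\bibitem{ms} J. Mueller, W. M. Schmidt, {\em On the number of good rational approximations to algebraic numbers}, Proc. Amer. Math. Soc. {\bf 106} (1989), 859--866.

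\bibitem{oberlin} D. M. Oberlin, {\em Affine dimension: measuring the vestiges of curvature}, Michigan Math. J. {\bf 51} (2003), 13--26.

\bibitem{petrov} F. V. Petrov, {\em On the number of rational points on a strictly convex curve}, Funct. Anal. Appl. {\bf 40} (2006), 24--33.

\bibitem{polya} G. P\'olya, {\em On the mean-value theorem corresponding to a given linear homogeneous differential equation}, Trans. Amer. Math. Soc. {\bf 24} (1922), 312--324.

\bibitem{runge} C. Runge, {\em \"Uber ganzzahlige L\"osungen von Gleichungen zwischen zwei Ver\"anderlichen}, J. reine angew. Math. {\bf 100} (1887), 425--435.

\bibitem{schmidt} W. M. Schmidt, {\em The subspace theorem in diophantine approximations}, Compositio Math. {\bf 69} (1989), 121--173.

\bibitem{siegel} C. L. Siegel, {\em \"Uber einige Anwendungen diophantischer Approximationen}, Abh. Preuss. Akad. Wiss. Phys.-Math. Kl. (1929), no. 1.

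\bibitem{wilkie} A. J. Wilkie, {\em Diophantine properties of sets definable in o-minimal structures}, J. Symbolic Logic {\bf 69} (2004), 851--861.

\end{thebibliography}

\bigskip

\noindent Keywords: integer points on curves, Siegel's theorem, uniformity, affine length, Subspace Theorem.

\medskip

\noindent MSC 2020: 11D45 (Primary); 11G30, 11J87, 11P21, 53A15 (Secondary).

\end{document}
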